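\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\OT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bK}{\overline K}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Homogenization of the Muskat problem]{Global existence and homogenization for the inhomogeneous Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two fluids with different densities and viscosities in a porous medium whose permeability oscillates on a small scale, with arbitrary contrast. We prove that stable fronts with small data exist for all time and follow the Muskat flow of the effective medium, uniformly in time and with an algebraic rate, in every dimension. The smallness condition is independent of the small scale in periodic media, and depends on it logarithmically in random media. For fast fronts the effective equation fails, although the Rayleigh--Taylor condition holds.
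\end{abstract}
\maketitle

\section{Introduction}

A real porous medium is heterogeneous on scales much smaller than the fronts which cross it. The usual Muskat problem replaces it by a constant effective permeability. This paper asks when that replacement is correct. The flow obeys Darcy's law
\[
\mu u=-K(X)(\nabla p+\rho e),\qquad \dv u=0,
\]
where $X=(x,y)\in\R^d\times\R=\R^n$, $d\ge1$, $e$ is the upward unit vector, $u$ is the velocity, $p$ is the pressure, and gravity has been normalized. The viscosity and the density take constant values $(\mu^\pm,\rho^\pm)$ in
\[
\Omega^\pm(t)=\{\pm(y-f(t,x))>0\},
\]
with $\mu^->0$, $\mu^+\ge0$ and, after a choice of units, $\rho^--\rho^+=1$. The permeability $K$ is a smooth field of symmetric matrices with
\begin{equation}\label{K}
\lambda^{-1}I\le K\le\lambda I,\qquad |\nabla K|\le\lambda,
\end{equation}
where $\lambda\ge1$ is arbitrary. Thus the unit of length is the size of the smallest heterogeneities. We take $K$ to be $L\Z^n$-periodic, and the unknowns to be $L\Z^d$-periodic in $x$. The interesting case is $L\to\infty$.

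The fluids are driven with a mean vertical flux $V\in\R$, which may be zero. Let $Y$ be the sum of a multiple of $y$ and a periodic function, such that $\dv(K\nabla Y)=0$ and $K\nabla Y\cdot e$ has mean one. Put $q^\pm=p+\rho^\pm y$ and $N=(-\nabla f,1)$. The pressure and the normal velocity are continuous across the interface $\Gamma=\{y=f\}$, which moves with the fluids. This gives the system
\[
(P)\quad\left\{\begin{array}{ll}
\dv(K\nabla q^\pm)=0&\text{in }\Omega^\pm,\\
q^--q^+=f&\text{on }\Gamma,\\
K\nabla q^\pm\cdot N=-\mu^\pm f_t&\text{on }\Gamma,\\
\nabla(q^\pm+\mu^\pm VY)\in L^2&\text{over one horizontal period of }\Omega^\pm,
\end{array}\right.
\]
with $f(0)=f_0$. The mean of $f_t$ is $V$. In the one-phase case $\mu^+=0$, the function $q^+$ is constant in space, and terms divided by $\mu^+$ are to be omitted.

The Rayleigh--Taylor function $\sigma$ is defined by $\nabla p^+-\nabla p^-=\sigma N$. The front is stable if
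\[
\sigma=1+\partial_yq^+-\partial_yq^->0\quad\text{on }\Gamma .
\]

For constant $K$, local existence in the stable regime with a viscosity jump is proved in \cite{CCG,NP}. Global existence under size restrictions is proved in \cite{CCGS,Cam} for equal viscosities, and in \cite{GGPS,Ng} for arbitrary ones.

For variable permeability, the theory concerns a step function. Local existence was obtained in \cite{BCG} for equal viscosities, and by Pernas-Casta\~no \cite{PC}, our starting point, for different viscosities and a curved step. Global results are given in \cite{GS,PS,AG}. In all these works the front stays away from the step, so it always lies in a homogeneous region.

Fronts which pass through the heterogeneities were studied by formal asymptotics and numerically in \cite{AMM}. Rigorous homogenization is known for one-phase Hele-Shaw flows \cite{KM,Po,TZ} and for special cases of the stationary dam problem \cite{Ro}. The Hele-Shaw results rely on a comparison principle or on an obstacle problem, and neither is available for two fluids. To our knowledge there was no homogenization theorem for $(P)$. The local theory only controls a time comparable to the size of one heterogeneity. Beyond that time one has to show that small wiggles do not accumulate, overturn the front, or change the sign of $\sigma$.

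We now introduce the quantities which measure the medium and the data. Let $\bK$ be a constant symmetric matrix with $\lambda^{-1}I\le\bK\le\lambda I$, and let $\beta\in(0,\frac12]$ and $1\le\ell\le L$. We say that $K$ has \emph{effective permeability $\bK$ above the scale $\ell$} if, for each $r\in[\ell,L]$, $\R^n$ can be tiled by cubes $Q$ of side at most $r$ such that
\begin{equation}\tag{H}\label{H}
\Big|\fint_Q(K-\bK)\nabla w\Big|\le\Big(\frac\ell r\Big)^\beta\Big(\fint_Q|\nabla w|^2\Big)^{1/2}
\end{equation}
for every $w\in H^1(Q)$ with $\dv(K\nabla w)=0$. In other words, Darcy's law with the tensor $\bK$ holds for single-fluid averages over large cubes.

Let $P_k$, $k\in\Z$, be Littlewood--Paley projections in $x$ onto $2^{k-1}\le|\xi|\le2^{k+1}$, and let $[\,\cdot\,]_a$ be the H\"older seminorm on $\R^d$. Fix $\alpha\in(0,1)$ and set
\[
D=|V|+\sum_k\norm{P_k\nabla f_0}_{L^\infty}+[\nabla f_0]_\alpha .
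\]
Let $\EE_0^a$ be the space of continuous periodic functions on $[0,T]\times\R^d$ with $\sup_t\norm{\cdot}_{C^a}<\infty$, and let $\EE_1^a=\{h\in C^1:\ h,h_t,\nabla h\in\EE^a_0\}$. A \emph{classical solution} on $[0,T]$ is a solution in $\EE_1^\alpha$.

Our main result is the following.

\begin{thm}\label{main}
There are $C_0,C,m\ge1$ and $\delta>0$, depending only on $n,\alpha,\beta,\lambda,\mu^\pm$, with the following property. Suppose that $K$ has effective permeability $\bK$ above the scale $\ell$, that $L\ge C_0\ell$, and that
\[
D\le\delta\,\ell^{-2m}.
\]
Then $(P)$ has a unique global classical solution. For all $t\ge0$ it satisfies
\begin{equation}\label{bound}
\sigma\ge\tfrac12,\qquad \norm{\nabla f}_{C^\alpha}+\norm{f_t}_{C^\alpha}\le C\ell^mD .
\end{equation}
If $\bar f$ is the solution with the same data and with permeability $\bK$, then
\begin{equation}\label{rate}
\sup_{t\ge0}\ \frac1L\norm{f-\bar f}_{L^\infty}\le C\Big(\frac\ell L\Big)^{\beta/2}\ell^mD .
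\end{equation}
\end{thm}

Neither the smallness condition nor \eqref{bound} depends on $L$, and $K$ need not be close to $\bK$. For constant $K$ the unit of length is arbitrary, and the condition on $f_0$ reduces to smallness in the critical space $\dot B^1_{\infty,1}$, as in \cite{Ng}.

For the applications we rescale to the unit torus $\T^d$. We write $\ep=1/L$ with $L$ a large integer, and $D_0=|V|+\norm{\nabla f_0}_{C^\alpha(\T^d)}$. The matrix $\bK$ is now the usual homogenized tensor, and $\bar f$ is the corresponding solution.

\begin{thm}[Periodic media]\label{per}
Let $K$ be smooth, positive definite and $\Z^n$-periodic, and let $\gamma\in(0,1)$. There are $\delta,C>0$, independent of $\ep$, such that for $D_0\le\delta$ the problem with permeability $K(X/\ep)$ has a unique global classical solution $f^\ep$. For all $t\ge0$ and all $x$,
\[
\sigma\ge\tfrac12,\qquad|\nabla f^\ep|+|f^\ep_t|\le CD_0,\qquad|f^\ep-\bar f|\le C\ep^\gamma D_0 .
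\]
\end{thm}

\begin{thm}[Random media]\label{ran}
Let $K(X)=F\big(\sum_{j\in\Z^n}\xi_j\phi(X-j)\big)$, where the $\xi_j$ are bounded i.i.d.\ random variables, $\phi\in C_c^\infty$, and $F$ is smooth with symmetric positive definite values. Define $K_L$ by repeating the variables with $j\in[0,L)^n$ periodically. There are $m',b>0$ such that the following holds for small $\ep$ with probability at least $1-\ep^2$. For all data with $D_0\le|\log\ep|^{-m'}$, the problem with permeability $K_L(X/\ep)$ has a unique global classical solution $f^\ep$. For all $t\ge0$ and all $x$,
\[
\sigma\ge\tfrac12,\qquad|\nabla f^\ep|+|f_t^\ep|\le1,\qquad|f^\ep-\bar f|\le\ep^b .
\]
\end{thm}

One might expect the Rayleigh--Taylor condition for $\bar f$ to be enough, with no smallness. It is not.

\begin{thm}[Fast fronts]\label{fail}
Let $d=1$, $\mu^\pm=1$ and $K=\kappa(x)I$, where $\kappa>0$ is smooth, $1$-periodic, nonconstant and of mean one. Let $f_0=0$, so that the effective solution is $\bar f=Vt$, with $\sigma\equiv1$. There are $V_*,c>0$, depending only on $\kappa$, such that every $\ep$-periodic classical solution with permeability $K(X/\ep)$ satisfies
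\[
\norm{f^\ep(t)-\bar f(t)}_{L^1(\T)}\ge c\,(|V|-V_*)\,t
\]
as long as it exists.
\end{thm}

A power of $\ell$ in Theorem \ref{main} is also unavoidable, although our $m$ is not optimal. We do not know whether the logarithm in Theorem \ref{ran} is needed. The Lipschitz bound in \eqref{K} is used, so we do not treat a front crossing an exact jump of $K$.

The proof borrows its guiding principle from Avellaneda--Lin \cite{AL} and Armstrong--Smart \cite{AS}: at large scales a solution inherits regularity from the effective equation. For stationary free boundaries this principle is used in \cite{AF}. Here there are two further obstacles. The Lipschitz norm is critical, so the errors have to be summed over all scales. Also, the pressure has no time regularity of its own, while the energy inequality only controls time averages.

The paper is organized as follows. Section \ref{sec:op} studies the operator $f\mapsto f_t$ and its linearization at the unit scale. In Section \ref{sec:flux} we use \eqref{H} to show that the Cauchy data of $q^\pm$ almost satisfy Green's identity for $\bK$.

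Section \ref{sec:trace} bounds weak norms of the Cauchy data by a small multiple of the local energy. Section \ref{sec:energy} bounds the local energy by those weak norms, using unique continuation. We run this loop twice, with and without a time average, and obtain the a priori estimate in Section \ref{sec:apriori}.

Section \ref{sec:dist} is devoted to the distance between $f$ and $\bar f$, and Section \ref{sec:nec} to the counterexamples. Theorems \ref{main}--\ref{ran} are proved in Section \ref{sec:concl}.

Unless otherwise stated, constants, including those implied by $\lesssim$, depend only on $n,\alpha,\beta,\lambda,\mu^\pm$. They do not depend on $\ell$, $L$ or $T$.

\section{The basic operator}\label{sec:op}

This section does not use \eqref{H}. We use the classical $C^{1,a}$ estimates for divergence form equations with $C^a$ coefficients, under Dirichlet, conormal or transmission conditions on a hyperplane \cite{GT,LU}.

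\subsection{The flattened problem}
Put $v^\pm(x,z)=q^\pm(x,z+f(x))$ and $g^\pm=v^\pm|_{z=0}$. Then $\nabla q=J\nabla v$ with $J=I-(\nabla f,0)\otimes e$. Setting $A=J^TK(x,z+f)J$, we have
\begin{equation}\label{flat}
\dv(A\nabla v^\pm)=0,\qquad g^--g^+=f,\qquad A\nabla v^\pm\cdot e\,|_{z=0}=-\mu^\pm f_t .
\end{equation}
Let $\Sigma_s=\{0<|z|<s\}$. Norms on $\Sigma_s$ are summed over its two halves. At a fixed time we regard $f_t$ in $(P)$ as an unknown and call it $\OT(f,V)$.

\begin{lem}\label{smooth}
Let $a\in(0,1)$. For $(f,V)\in C^{1,a}\times\R$ the elliptic problem has a solution, unique up to a common constant, and $\nabla v^\pm$ is bounded, uniformly on bounded sets of data. The maps $(f,V)\mapsto\nabla v\in C^a(\Sigma_4)$ and $(f,V)\mapsto\OT\in C^a$ are smooth, and their derivatives are bounded on bounded sets.
\end{lem}

\begin{proof}
For $\norm f_{C^{1,a}}<H$ use instead the change of variables $y=z+\vartheta(z)f(x)$, where $\vartheta\in C_c^\infty$ equals $1$ on $[-4,4]$ and $|\vartheta'|\le1/(2H)$. Add $\mu^\pm VY(x,z)$ to the unknowns. We obtain a transmission problem across $z=0$, or a Dirichlet problem if $\mu^+=0$. Its right-hand side is the divergence of a field with bounded support in $z$. The coefficients and this field depend smoothly on $(f,V)$ in $C^a$, and the jump does so in $C^{1,a}$.

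By the Lax--Milgram theorem and the Schauder estimates, the problem is boundedly invertible in the space of functions, modulo constants, whose gradient is in $L^2\cap C^a$ on each side. Since inversion is a smooth map, the lemma follows.
\end{proof}

For a classical solution on $[0,T]$ we define
\[
E=\sup_{t\le T}\big(\norm{\nabla f}_{C^\alpha}+\norm{\nabla v}_{C^\alpha(\Sigma_2)}\big).
\]
Through Section \ref{sec:dist} we assume that $E\le\eta_*$. Here $\eta_*\le1$ is a small constant, which will be decreased finitely many times. Note that
\begin{equation}\label{Econtrols}
\norm{f_t}_{C^\alpha}\lesssim E,\qquad|\sigma-1|\le E .
\end{equation}

For a constant positive definite matrix $A_0=(A_{ij})$, let $\Lambda_{A_0}$ be the Fourier multiplier with symbol
\[
\Lambda_{A_0}(\xi)=\Big(A_{nn}\sum_{i,j\le d}A_{ij}\xi_i\xi_j-\Big(\sum_{i\le d}A_{in}\xi_i\Big)^2\Big)^{1/2}\approx|\xi| .
\]
A decaying solution of $\dv(A_0\nabla W)=0$ in $\pm z>0$ satisfies $A_0\nabla W\cdot e=\mp\Lambda_{A_0}W$ on $z=0$. Let $\tilde P_k$ be a fattened projection, with $\tilde P_kP_k=P_k$. We recall the standard bound
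\begin{equation}\label{poisson}
\norm{\text{kernel of }e^{-t\Lambda_{A_0}}\tilde P_k}_{L^1}\lesssim e^{-ct2^k}.
\end{equation}
We write $\mu=\mu^++\mu^-$ from now on.

\subsection{Estimates on the inverse operator}

\begin{lem}\label{schauder}
Let $a\in\{\alpha,\alpha/2\}$, $s\in\{1,2\}$ and $h\in\EE_1^a$. Let $\nabla w$ and $G$ be bounded in $C^a(\Sigma_{2s})$ uniformly in $t$. Suppose that $\dv(A\nabla w^\pm+G^\pm)=0$ and that, on $z=0$,
\[
w^--w^+=h,\qquad(A\nabla w^\pm+G^\pm)\cdot e=-\mu^\pm(h_t-\varphi).
\]
Then $\cQ:=\sup_t(\norm{\nabla h}_{C^a}+\norm{h_t}_{C^a}+\norm{\nabla w}_{C^a(\Sigma_s)})\lesssim\mathcal D$, where
\[
\mathcal D=\norm{\nabla h(0)}_{C^a}+\sup_{t,x_0}\big(\norm\varphi_{C^a}+\norm G_{C^a(\Sigma_{2s})}+\norm{\nabla w}_{L^2(\Sigma_{2s}\cap\{|x-x_0|<1\})}\big).
\]
\end{lem}

\begin{proof}
Let $M=\mathcal D+\sup_t\norm{\nabla w}_{L^\infty(\Sigma_s)}$, so that $|\nabla h|+|h_t|\lesssim M$. The conormal Schauder estimate gives $\cQ\lesssim\sup_t[h_t]_a+M$. Interpolation gives $M\le\nu\cQ+C_\nu\mathcal D$ for every $\nu>0$. It therefore suffices to prove, for $0<\varrho<1/2$, that
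\begin{equation}\label{loc}
\sup_t[h_t]_a\le C(\eta_*+\varrho)\cQ+C_\varrho M .
\end{equation}

Fix $(t_0,x_0)$ and let $A_0=A(t_0,x_0,0)$. Let $\zeta(t,x,z)$ be a cutoff which equals $1$ within distance $\varrho/2$ of $(t_0,x_0,0)$ and is supported within distance $\varrho$. On its support $|A-A_0|\lesssim\eta_*+\varrho$. Put
\begin{gather*}
h_0=h(t_0,x_0),\qquad c^+=w^+(t,x_0,0),\qquad c^-=c^++h_0,\\
W^\pm=\zeta(w^\pm-c^\pm),\qquad H=\zeta|_{z=0}(h-h_0),\\
\tilde G=\zeta\big((A-A_0)\nabla w+G\big)-(w-c)A_0\nabla\zeta .
\end{gather*}
On the support of $\zeta$ we have $|w-c|+|h-h_0|\lesssim M$. So $[\tilde G]_a$ is bounded by the right side of \eqref{loc}. Moreover $A_0\nabla W+\tilde G=\zeta(A\nabla w+G)$, and the divergence of this field is bounded by $C_\varrho M$.

Subtract from $W^\pm$ the $A_0$-harmonic extension of its trace, and apply the Dirichlet Schauder estimate in the half-space to the difference. The boundary conditions become
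\[
\mu^\pm H_t=\pm\Lambda_{A_0}W^\pm|_{z=0}+r^\pm,
\]
with $[r^\pm]_a$ bounded by the right side of \eqref{loc}. Adding them, $\mu H_t+\Lambda_{A_0}H=r^++r^-$. Duhamel's formula, \eqref{poisson}, and $[F]_a\approx\sup_k2^{ka}\norm{P_kF}_{L^\infty}$ give
\[
\sup_t[H_t]_a\lesssim[\nabla H(0)]_a+\sup_t[r^++r^-]_a .
\]
Here $[\nabla H(0)]_a\le C_\varrho M$. This proves \eqref{loc} for pairs of points at distance less than $\varrho/2$. For the other pairs we use $|h_t|\lesssim M$.
\end{proof}

Define $\mathcal L_fh=\big(h_t-\partial_f\OT(f,V)h,\ h(0)\big)$.

\begin{lem}\label{lin}
For $a\in\{\alpha,\alpha/2\}$ we have $\norm h_{\EE_1^a}\le C_*\norm{\mathcal L_fh}_{\EE_0^a\times C^{1,a}}$. The constant $C_*$ may depend on $K$, $L$, and upper bounds for $T$ and $\sup|f|$.
\end{lem}

\begin{proof}
Let $w$ and $A'$ be the derivatives of $v$ and $A$ with respect to $f$ in the direction $h$. Differentiating \eqref{flat}, we see that Lemma \ref{schauder} applies with $s=1$, $G=A'\nabla v$ and $\varphi=h_t-\partial_f\OT h$. We have
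\[
\norm G_{C^a(\Sigma_2)}\le CE\norm{\nabla h}_{C^a}+C_*\norm h_{C^1},\qquad
\norm{\nabla w}_{L^\infty(\Sigma_2)}\le C_*\norm h_{C^{1,a/2}},
\]
the second by Lemma \ref{smooth} with exponent $a/2$. We absorb the term containing $E$, and interpolate $C^{1,a/2}$ between $C^{1,a}$ and $L^\infty$. On every interval $[0,t]$ this gives the assertion with the extra term $C_*\sup_{[0,t]}\norm h_{L^\infty}$. Since $h(t)=h(0)+\int_0^th_t$, Gronwall's lemma removes that term.
\end{proof}

\section{Estimates on the averaged flux}\label{sec:flux}

Fix $(t,x_0)$ and let $X_0=(x_0,f(t,x_0))$. In the variables $(x,z)$, let $B_r^\pm$ be the half-balls centered at $(x_0,0)$, and let $B_r'$ be their common face. Define
\[
\cN_r(t,x_0)=\Big(r^{-n}\sum_\pm\int_{B_r^\pm}|\nabla v^\pm|^2\Big)^{1/2},\qquad
\cN_r^*=\Big(\sum_{j\ge0}2^{-j}\cN_{2^jr}^2\Big)^{1/2},
\]
and
\[
b=\frac\beta2,\qquad\omega(r)=\Big(\frac\ell{\min(r,L)}\Big)^b,\qquad\varpi_r(X)=\frac r{(r+|X-X_0|)^{n+1}} .
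\]

\begin{lem}\label{avg}
Let $Z$ be a Lipschitz vector field on $\Omega^\pm$ with $|Z|+r|\nabla Z|\le\varpi_r$. Then
\[
\Big|\int_{\Omega^\pm}(K-\bK)\nabla q^\pm\cdot Z\Big|\lesssim\omega(r)\,\cN_r^* .
\]
\end{lem}

\begin{proof}
We have $\int\varpi_r\lesssim1$ and $\int_{\Omega^\pm}\varpi_r|\nabla q^\pm|^2\lesssim(\cN_r^*)^2$. For $r\le\ell$ the claim is thus the Cauchy--Schwarz inequality.

For $r>\ell$, use the tiling in \eqref{H} at the scale $s=(\ell\min(r,L))^{1/2}$. The weight $\varpi_r$ is comparable to a constant on each cube. On a cube contained in $\Omega^\pm$, replace $Z$ by its value at the center and apply \eqref{H}. Together these cubes contribute at most $C\big(s/r+(\ell/s)^\beta\big)\cN_r^*$. The cubes meeting $\Gamma$ lie in a strip on which the integral of $\varpi_r$ is at most $Cs/r$. They contribute at most $C(s/r)^{1/2}\cN_r^*$. All three factors are at most $\omega(r)$, because $b\le1/4$.
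\end{proof}

Let $\mathcal G$ be the fundamental solution of $\dv(\bK\nabla\cdot)$ in $\R^n$. Set
\[
\cK_r^\pm(X)=r\,\nabla\partial_y\mathcal G(X\pm re),\qquad B^\pm=\mu^\pm f_t\,e+\bK(\nabla g^\pm,0),
\]
and $\Delta f=f(x_0+x)-f(x_0)$. In the region $\pm y\ge-|x|$, which contains $\Omega^\pm-X_0$, we have
\begin{equation}\label{ker}
|\nabla^j\cK_r^\pm(X)|\lesssim r\,(r+|X|)^{-n-j},\qquad j=0,1,2 .
\end{equation}

\begin{lem}\label{green}
The integrals
\[
I_r^\pm(t,x_0)=\int_{\R^d}B^\pm(x_0+x)\cdot\cK_r^\pm(x,\Delta f)\,dx
\]
satisfy $|I_r^\pm|\lesssim\omega(r)\cN_r^*$. They vanish if $K\equiv\bK$.
\end{lem}

\begin{proof}
Translate $X_0$ to the origin and let $\Phi=e\cdot\cK_r^\pm$. Then $\Phi$ is $\bK$-harmonic near $\overline{\Omega^\pm}$, $\nabla\Phi=\partial_y\cK_r^\pm$, and $\bK\cK_r^\pm$ is divergence free. Denoting the horizontal part of a vector by a prime, we get on $\Gamma$
\[
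\bK\nabla\Phi\cdot N=-\dv_x\big[(\bK\cK_r^\pm)'(x,\Delta f)\big].
\]
The gradient of $q^\pm$ is bounded, so \eqref{ker} justifies the integrations by parts
\begin{align*}
\int_{\Omega^\pm}K\nabla q^\pm\cdot\nabla\Phi&=\pm\int\mu^\pm f_t\,\Phi\,dx,\\
\int_{\Omega^\pm}\bK\nabla q^\pm\cdot\nabla\Phi&=\mp\int g^\pm\,\bK\nabla\Phi\cdot N\,dx=\mp\int\nabla g^\pm\cdot(\bK\cK_r^\pm)'\,dx .
\end{align*}
Hence
\begin{equation}\label{id}
I_r^\pm=\pm\int_{\Omega^\pm}(K-\bK)\nabla q^\pm\cdot\nabla\Phi ,
\end{equation}
and Lemma \ref{avg} applies.
\end{proof}

\section{Estimates on $f_t$ and $\nabla g^\pm$}\label{sec:trace}

We extend functions of $(t,x)$ by zero to $t<0$. For $\tau>0$ we set
\[
\norm F_\tau=\sup_{t_0\le T,\ x}\Big(\frac1\tau\int_{t_0-\tau}^{t_0}|F(t,x)|^2dt\Big)^{1/2},\qquad\norm F_0=\sup|F| .
\]
These norms are invariant under translations in $x$ and do not increase under delays in $t$. By Minkowski's inequality, convolutions in $x$ and Duhamel integrals are therefore estimated as in $L^\infty$. Let
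\[
\Theta=(f_t,\nabla g^+,\nabla g^-),\qquad\mathring I_r^\pm=\int B^\pm(x_0+x)\cdot\cK_r^\pm(x,0)\,dx .
\]
Both $B^\pm$ and $\nabla f$ are fixed linear functions of $\Theta$. The mean of $\Theta$ is $(V,0,0)$, and $P_k\Theta=0$ when $2^{-k}>L$.

The next lemma is linear and uses only the relation $f=g^--g^+$. It will also be applied to a difference of solutions.

\begin{lem}\label{duh}
For $\tau\ge0$ and $r=2^{-k}$,
\[
\norm{P_k\Theta}_\tau\lesssim\norm{P_k\nabla f_0}_{L^\infty}+\sum_\pm\norm{\mathring I_r^\pm}_\tau .
\]
\end{lem}

\begin{proof}
Write $\Lambda=\Lambda_{\bK}$ and $\cR^\pm=\mu^\pm f_t\mp\Lambda g^\pm$. On $y=0$ we have $-\dv_x(\bK\cK_r^\pm)'=\bK\nabla\Phi\cdot e=\mp\Lambda\Phi$, with $\Phi$ as above. Therefore
\[
\mathring I_r^\pm=r^{-d}\int\cR^\pm(x_0+x)\,\partial_y^2\mathcal G(x/r,\pm1)\,dx .
\]
For $\xi\ne0$ and $\pm y>0$, the Fourier transform of $\mathcal G$ in $x$ is a constant multiple of $\Lambda(\xi)^{-1}e^{ys_\pm(\xi)}$, where $\bK_{nn}s_\pm=\mp\Lambda(\xi)-i\sum_{j\le d}\bK_{jn}\xi_j$. Since $s_\pm\neq0$, the transform of $\partial_y^2\mathcal G(\cdot,\pm1)$ is smooth and nonzero away from the origin. Dividing by it gives $\norm{P_k\cR^\pm}_\tau\lesssim\norm{\mathring I_r^\pm}_\tau$.

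Now $\mu f_t+\Lambda f=\cR^++\cR^-$. Duhamel's formula and \eqref{poisson} give the required bound for $2^k\norm{P_kf}_\tau$. The same equation then bounds $P_kf_t$, and the definition of $\cR^\pm$ bounds $P_k\nabla g^\pm$.
\end{proof}

Let $R\in[\ell,L]$ be a scale to be chosen. Define
\[
M_\tau=\sup_{r\ge R}\norm{\cN_r}_\tau,\qquad
\cW_r(t,x_0)=\sup_\psi\Big|r^{-d}\int\Theta(t,x_0+x)\,\psi(x/r)\,dx\Big|,
\]
where $\psi$ ranges over the smooth functions supported in the unit ball with $\norm\psi_{C^{n+1}}\le1$. By Lemma \ref{smooth}, $M_\tau$ is finite.

\begin{prop}\label{weak}
For $r\ge R$ and $\tau\ge0$, with a constant independent of $R$ and $\tau$,
\[
\norm{\cW_r}_\tau\lesssim D+E^2+(\ell/R)^bM_\tau .
\]
\end{prop}

\begin{proof}
Let $\theta_k=\norm{P_k\Theta}_\tau$, so that $\theta_k\lesssim E$. We first show that
\begin{equation}\label{env}
\theta_k\lesssim\norm{P_k\nabla f_0}_{L^\infty}+E\sum_j2^{-|j-k|/2}\theta_j+(\ell2^k)^b\norm{\cN^*_{2^{-k}}}_\tau .
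\end{equation}
We may assume that $s=2^{-k}\le L$. Put $\mathbf a=\sum_{j\le k}P_j\nabla f(t,x_0)$, so that $|\mathbf a|\le CE\le1$. Omitting the signs $\pm$, we split $I_s-\mathring I_s=J_1+J_2$, where
\begin{align*}
J_1&=\int B(x_0+x)\cdot\big[\cK_s(x,\Delta f)-\cK_s(x,\mathbf a\cdot x)\big]dx,\\
J_2&=\int B(x_0+x)\cdot k_{\mathbf a}(x)\,dx,\qquad k_{\mathbf a}(x)=\cK_s(x,\mathbf a\cdot x)-\cK_s(x,0).
\end{align*}

For $J_1$, fix $x$ and decompose $f$ into frequencies. Taylor's formula and Bernstein's inequality give, as a function of $(t,x_0)$,
\[
\norm{\Delta f-\mathbf a\cdot x}_\tau\lesssim\sum_{j\le k}|x|\,(2^j|x|)^{1/2}\theta_j+\sum_{j>k}2^{-j}\theta_j .
\]
By \eqref{ker} and $|B|\lesssim E$, we have to integrate this against $Es(s+|x|)^{-d-2}$. The result is $\norm{J_1}_\tau\lesssim E\sum_j2^{-|j-k|/2}\theta_j$.

For $J_2$, \eqref{ker} gives
\[
|k_{\mathbf a}|+(s+|x|)|\nabla k_{\mathbf a}|\lesssim Es(s+|x|)^{-d-1}.
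\]
Moreover $\int k_{\mathbf a}=0$. Indeed, on a hyperplane missing the pole, the equation for $\mathcal G$ expresses each second derivative as a sum of tangential derivatives of first derivatives, and these integrate to zero. We write $J_2=\sum_j\int P_jB(x_0+x)\cdot\tilde P_jk_{\mathbf a}\,dx$ and let $\phi_j$ be the kernel of $\tilde P_j$. For $j\le k$ the cancellation gives
\[
|\tilde P_jk_{\mathbf a}(x)|\lesssim E\int|\phi_j(x-x')-\phi_j(x)|\frac{s\,dx'}{(s+|x'|)^{d+1}} .
\]
For $j>k$ we put one derivative on $k_{\mathbf a}$, which gains a factor $2^{k-j}$. In both cases $|\tilde P_jk_{\mathbf a}|$ has a majorant independent of $\mathbf a$, with integral at most $CE2^{-|j-k|/2}$. So $J_2$ obeys the same bound as $J_1$. Now \eqref{env} follows from Lemmas \ref{green} and \ref{duh}.

Sum \eqref{env} over $2^kR\le1$. Only finitely many of these $\theta_k$ are nonzero, and $\norm{\cN^*_{2^{-k}}}_\tau\lesssim M_\tau$. The terms $\theta_j$ with $2^jR\le1$ are absorbed because $E$ is small. For the others we use $\theta_j\lesssim E$. Thus
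\[
\sum_{2^kR\le1}\theta_k\lesssim D+E^2+(\ell/R)^bM_\tau .
\]
If $2^kR>1$, then $\norm{\cN^*_{2^{-k}}}_\tau\lesssim(2^kR)^{n/2}M_\tau$, and \eqref{env} gives
\[
\theta_k\lesssim D+E^2+(2^kR)^n(\ell/R)^bM_\tau .
\]
Finally, $|\tilde P_k(r^{-d}\psi(\cdot/r))|$ has a majorant independent of $\psi$, with integral at most $C\min(1,(2^kr)^{-n-1})$. Hence
\[
\norm{\cW_r}_\tau\lesssim|V|+\sum_k\min\big(1,(2^kR)^{-n-1}\big)\theta_k ,
\]
and the proposition follows.
\end{proof}

\section{Estimates on the local energy}\label{sec:energy}

We now bound $M_\tau$ in terms of $\cW_r$. The intermediate quantity is the oscillation
\[
\cO_r=\frac1r\sum_\pm\min_{c^\pm\in\R}\Big(r^{-n/2}\norm{v^\pm-c^\pm}_{L^2(B_r^\pm)}+r^{-d/2}\norm{g^\pm-c^\pm}_{L^2(B_r')}\Big).
\]

\subsection{Estimates on the oscillation}

\begin{lem}\label{osc}
For every $\nu>0$,
\[
\cO_r\le\nu\cN_r+C_\nu\big(\cW_r+(E+\omega(r))\cN_r^*\big).
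\]
\end{lem}

\begin{proof}
We claim that every $w\in H^1(B_1^\pm)$ satisfies
\begin{multline*}
\min_c\big(\norm{w-c}_{L^2(B_1^\pm)}+\norm{w-c}_{L^2(B_1')}\big)\le\frac\nu2\norm{\nabla w}_{L^2(B_1^\pm)}\\
+C_\nu\sup_\Psi\Big(\Big|\int_{B_1'}w\nabla_x\Psi\Big|+\Big|\int_{B_1^\pm}\bK\nabla w\cdot\nabla\Psi\Big|\Big),
\end{multline*}
where $\Psi\in C_c^\infty(B_1)$ and $\norm\Psi_{C^{n+1}}\le1$. Suppose not. The embedding and the trace map into $L^2$ are compact, and so is the set of admissible matrices $\bK$. We thus obtain a nonconstant $w$ for which the supremum vanishes. Its trace is a constant. Extended by this constant to the other half-ball, $w$ is $\bK$-harmonic in $B_1$, hence analytic, hence constant. This contradiction proves the claim.

Apply the claim to $w(X)=v^\pm((x_0,0)+rX)/r$. The first integral is at most $\cW_r$. In the second one we write
\[
\bK\nabla v=A\nabla v-(K-\bK)\nabla q+O(E|\nabla v|).
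\]
By \eqref{flat}, the first term contributes $\pm\mu^\pm r^{-d}\int f_t(x_0+x)\Psi(x/r,0)\,dx$, which is $O(\cW_r)$. The second is $O(\omega(r)\cN_r^*)$, by Lemma \ref{avg} with
\[
Z=r^{-n}(\nabla\Psi)\Big(\frac{x-x_0}r,\frac{y-f(x)}r\Big).
\]
The third is $O(E\cN_r)$.
\end{proof}

\subsection{The energy inequality}

\begin{lem}\label{cacc}
With constants independent of $R$,
\begin{align*}
M_0&\lesssim\sup_{r\ge R}\norm{\cO_r}_0+\norm{\nabla f}_0,\\
M_R&\lesssim\sup_{r\ge R}\norm{\cO_r}_R+\norm{\cW_R}_R+D .
\end{align*}
\end{lem}

\begin{proof}
Let $r\ge R$, let $\zeta$ be a cutoff for $B_r$ in $B_{2r}$, and let $c^\pm$ be the optimal constants in $\cO_{2r}$. Given a $C^1$ function $F(t,x)$, put
\[
h=f-F,\qquad w^+=v^+-c^+,\qquad w^-=v^--c^+-F .
\]
Then $w^--w^+=h$ on $z=0$. Testing \eqref{flat} with $\zeta^2w^\pm/\mu^\pm$ gives
\[
\sum_\pm\frac1{\mu^\pm}\int_{\pm z>0}A\nabla v^\pm\cdot\nabla(\zeta^2w^\pm)=-\int_{z=0}\zeta^2hf_t .
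\]
To estimate $w^-$ in $L^2$, note that $w^-=(v^--c^-)+h-(g^--c^-)+(g^+-c^+)$. Ellipticity and Young's inequality then yield
\begin{equation}\label{en}
c\,\cN_r^2+r^{-n}\int_{z=0}\zeta^2hf_t\le C\Big(\cO_{2r}^2+\fint_{B_{2r}'}\big(|\nabla F|^2+r^{-2}h^2\big)\Big).
\end{equation}
The choice $F=f$ gives the first assertion.

For the second, let $F$ be the convolution of $f$ in $x$ with a standard mollifier supported in $|x|<R$. Then
\[
|\nabla F|+|F_t|\lesssim\cW_R,\qquad\fint_{|x'-x|<R}h^2\,dx'\lesssim R^2\cO_{2R}(t,x)^2 .
\]
Define
\[
\mathcal H(t)=\frac{r^{-n}}2\int_{z=0}\zeta^2h^2,\qquad\Xi(t)=\cO_{2r}(t,x_0)^2+\fint_{B_{3r}'}\big(\cW_R^2+\cO_{2R}^2\big)\,dx .
\]
Since $r\ge R$, we have $\fint_{B'_{2r}}h^2\lesssim R^2\Xi$, so $\mathcal H\lesssim R\,\Xi$. Also $\mathcal H(0)\lesssim RD^2$. Using $hf_t=\partial_t(h^2/2)+hF_t$ in \eqref{en}, we get
\[
c\,\cN_r^2+\mathcal H'\le C\,\Xi .
\]
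Multiply by $\min(1,(t-t_0+2R)/R)$ and integrate from $\max(0,t_0-2R)$ to $t_0$. This gives
\[
\int_{t_0-R}^{t_0}\cN_r^2\,dt\lesssim\int_{t_0-2R}^{t_0}\Xi\,dt+RD^2,
\]
which implies the second assertion.
\end{proof}

\begin{prop}\label{large}
There is $C_0\ge5$ such that, if $R=C_0\ell\le L$, then
\[
M_R\lesssim D+E^2,\qquad M_0\lesssim D+E^2+\norm{\nabla f}_0 .
\]
\end{prop}

\begin{proof}
For $r\ge R$ we have $\omega(r)\le C_0^{-b}$ and $\norm{\cN_r^*}_\tau\lesssim M_\tau$. Proposition \ref{weak} and Lemma \ref{osc} give
\[
\norm{\cO_r}_\tau+\norm{\cW_r}_\tau\le\big(\nu+C_\nu(\eta_*+C_0^{-b})\big)M_\tau+C_\nu(D+E^2).
\]
Insert this in Lemma \ref{cacc}, with $\tau=0$ and with $\tau=R$. Choose $\nu$ small, then $C_0$ large and $\eta_*$ small. The finite quantity $M_\tau$ is absorbed.
\end{proof}

From now on $R=C_0\ell\le L$.

\section{A priori estimates on $f$}\label{sec:apriori}

It remains to pass from the scale $R$ to the unit scale. Only here do we lose a power of $\ell$.

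\begin{prop}\label{apriori}
There are $C_1,m\ge1$ such that every classical solution with $E\le\eta_*$ satisfies
\[
E+\sup_{r>0}\norm{\cN_r}_0\le C_1\ell^m(D+E^2).
\]
\end{prop}

\begin{proof}
Lemma \ref{schauder}, with $s=2$, $w=v$, $h=f$ and $G=\varphi=0$, gives $E\lesssim D+R^{n/2}M_0$. Also $\cN_r\lesssim E$ for $r\le1$, and $\cN_r\le R^{n/2}M_0$ for $r\ge1$. By Proposition \ref{large},
\begin{equation}\label{almost}
E+\sup_{r>0}\norm{\cN_r}_0\lesssim R^{n/2}\big(D+E^2+\norm{\nabla f}_0\big).
\end{equation}

We estimate $\nabla f$ using $M_R$. Let $0<\eta<1$ and $|t-t'|\le\eta$. Then $|f(t)-f(t')|\lesssim\eta E$. Interpolating with the $C^{1,\alpha}$ bound,
\[
|\nabla f(t)-\nabla f(t')|\lesssim\eta^{\alpha/(1+\alpha)}E\le\eta^{\alpha/2}E .
\]
Fix $(t,x_0)$. If $t\le\eta$, take $t'=0$. Otherwise there is $t'\in(t-\eta,t)$ with $\cN_R(t',x_0)^2\le(R/\eta)M_R^2$. Comparing $\nabla v^\pm(t',x_0,0)$ with its average on $B_\eta^\pm$, and using $f=g^--g^+$, we get
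\[
|\nabla f(t',x_0)|\lesssim\eta^\alpha E+(R/\eta)^{(n+1)/2}M_R .
\]
In both cases Proposition \ref{large} gives
\[
\norm{\nabla f}_0\lesssim\eta^{\alpha/2}E+(R/\eta)^{(n+1)/2}(D+E^2).
\]
Take $\eta=cR^{-n/\alpha}$ with $c$ small. The term linear in $E$ is then absorbed in \eqref{almost}, and the claim follows with $2m=n+(n+1)(1+n/\alpha)$.
\end{proof}

\section{Evolution of the distance between $f$ and $\bar f$}\label{sec:dist}

Let $\bar f$ be a classical solution with permeability $\bK$ and the same data $(f_0,V)$. We mark its associated quantities with a bar.

\begin{prop}\label{dist}
For every $\gamma\in(0,1)$ there are $\eta_\gamma,C_\gamma>0$ with the following property. If $E+\bar E\le\eta_\gamma$ and $|I_r^\pm|\le Sr^{-\gamma}$ for $0<r\le L$, then
\[
\sup_t[f-\bar f]_{1-\gamma}\le C_\gamma S,\qquad\sup|f-\bar f|\le C_\gamma SL^{1-\gamma}.
\]
\end{prop}

\begin{proof}
Constants in this proof may depend on $\gamma$. The function $\Theta-\bar\Theta$ is bounded, periodic and of mean zero. So
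\[
\cQ=\sup_k2^{-k\gamma}\norm{P_k(\Theta-\bar\Theta)}_0
\]
is finite, and $[f-\bar f]_{1-\gamma}\lesssim\cQ$. Let $r=2^{-k}\le L$. Since $\bar I_r^\pm=0$ by Lemma \ref{green},
\[
\int(B-\bar B)\cdot\cK_r(x,0)\,dx=I_r-\int B\cdot\big[\cK_r(x,\Delta f)-\cK_r(x,\Delta\bar f)\big]dx-\int(B-\bar B)\cdot\bar k\,dx,
\]
where $\bar k(x)=\cK_r(x,\Delta\bar f)-\cK_r(x,0)$, and $B,\bar B$ are evaluated at $x_0+x$. By \eqref{ker}, the second term on the right is at most
\[
CE\cQ\int\frac{r|x|^{1-\gamma}}{(r+|x|)^{d+2}}\,dx\lesssim E\cQ\,2^{k\gamma}.
\]
Also $\norm{\bar k}_{L^1}+r\norm{\nabla\bar k}_{L^1}\lesssim\bar E$. So the third term is at most
\[
C\bar E\cQ\sum_j2^{j\gamma}\min(1,2^{k-j})\lesssim\bar E\cQ\,2^{k\gamma}.
\]
Lemma \ref{duh}, applied to the difference of the two solutions, gives $\cQ\lesssim S+(E+\bar E)\cQ$. This proves the first estimate. The second follows because $f-\bar f$ has mean zero.
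\end{proof}

\section{Necessity of the smallness condition}\label{sec:nec}

\subsection{Proof of Theorem \ref{fail}}
The inequality is invariant under the scaling $f^\ep(t,x)=\ep f(t/\ep,x/\ep)$, so we take $\ep=L=1$. Here $Y=y$. The field $u-V\kappa e$ is bounded, divergence free and square integrable on $\T\times\R$. It therefore has zero vertical flux, and equals $(-\psi_y,\psi_x)$ with $\psi$ Lipschitz and periodic in $x$.

Let $\pi=q^++Vy$ in $\Omega^+$ and $\pi=q^-+Vy-y$ in $\Omega^-$. This function is continuous across $\Gamma$, and Darcy's law reads
\[
\kappa^{-1}(-\psi_y,\psi_x)=-\nabla\pi-\mathbf 1_{\Omega^-}e .
\]
Taking the curl, and integrating the first component in $x$, we get
\[
\dv(\kappa^{-1}\nabla\psi)=-\partial_x\mathbf 1_{\Omega^-},\qquad\frac d{dy}\int_\T\kappa^{-1}\psi\,dx=0 .
\]
Normalize $\psi$ so that the last integral vanishes. Then $\int_\T\psi^2dx\le C\int_\T\psi_x^2dx$ on every horizontal line. Test the equation with $\psi e^{-\nu|y-y_0|}$, where $\nu=\nu(\kappa)$ is small. This gives
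\[
\int_{\T\times\R}(\psi^2+|\nabla\psi|^2)\,e^{-\nu|y-y_0|}\le C(\kappa)\quad\text{for every }y_0 .
\]
The local boundedness estimate \cite[Theorem 8.17]{GT} then gives $|\psi|\le C(\kappa)$, independently of $f$ and $V$.

The kinematic condition is $f_t=V\kappa+\partial_x[\psi(x,f)]$. Therefore
\[
\frac d{dt}\int_\T(f-Vt)(\kappa-1)\,dx=V\int_\T(\kappa-1)^2dx-\int_\T\psi(x,f)\,\kappa'\,dx .
\]
The last integral is bounded by a constant depending only on $\kappa$. Integrating in time proves the theorem.\qed

\subsection{The dependence on $\ell$}
We use a Meyers-type medium with $n=2$. For large $\ell$, choose a smooth function $s(r)>0$ which is constant on $[0,1]$ and equals $1$ on $[\ell,\infty)$. We require that $rs'/s$ takes values in $[-\frac12,0]$, equals $-\frac12$ on $[2,\ell-1]$, and has derivative bounded by $1$. Then $s(0)\approx\ell^{1/2}$. Put
\[
\Psi(X)=s(|X|)X,\qquad K=\det(\nabla\Psi)\,(\nabla\Psi^T\nabla\Psi)^{-1},
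\]
and extend $K$ and $\Psi-X$ periodically, with $L\gg\ell$. Then \eqref{K} holds with an absolute constant $\lambda$. In each period $K=I$ outside a disc of radius $\ell$. So, by the Cauchy--Schwarz inequality, $K$ has effective permeability $I$ above the scale $C\ell$.

Here $Y=\Psi_2$, which vanishes on $y=0$. For $f_0=0$ the initial potentials are therefore $q^\pm=-\mu^\pm VY$. At the origin,
\[
f_t=Vs(0),\qquad\sigma=1+(\mu^--\mu^+)Vs(0).
\]
Thus \eqref{bound} requires a power of $\ell$. If $\mu^+\neq\mu^-$, the Rayleigh--Taylor condition fails for some data with $D\approx\ell^{-1/2}$.

\section{Conclusion of the global existence and homogenization}\label{sec:concl}

\subsection{Proof of Theorem \ref{main}}
Fix $T$. We solve $(P)$ with data $(sf_0,sV)$ by continuation in $s\in[0,1]$. Elements of $\EE_1^\alpha$ are continuous in time with values in $C^{1,\alpha/2}$. So, by Lemma \ref{smooth},
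\[
(s,f)\mapsto\big(f_t-\OT(f,sV),\ f(0)-sf_0\big)
\]
is a $C^1$ map from $\R\times\EE_1^\alpha$ to $\EE_0^\alpha\times C^{1,\alpha}$, and $E$ is a continuous function of $(s,f)$. We recall that if every operator on a norm-continuous path is bounded below, and one of them is onto, then all are invertible.

At $s=0$ the solution is $f=0$. Join $K$ to $I$ by a segment. This preserves \eqref{K}, so $\mathcal L_0$ is bounded below along the segment by Lemma \ref{lin}. For $K=I$ we have $\mathcal L_0h=(h_t+\Lambda_Ih/\mu,\,h(0))$, which is onto by Duhamel's formula and \eqref{poisson}. Hence $\mathcal L_0$ is invertible for $K$.

Let $E_*=\min(\eta_*,(2C_1\ell^m)^{-1})$. If $\delta$ is small, Proposition \ref{apriori} shows that
\begin{equation}\label{boot}
E\le E_*\quad\Longrightarrow\quad E+\sup_{r>0}\norm{\cN_r}_0\le2C_1\ell^mD\le E_*/2 .
\end{equation}
The implicit function theorem gives a $C^1$ curve of solutions $f^s$ starting at $0$. By \eqref{boot}, $E\le E_*/2$ along it. Consequently $|f^s|\le\norm{f_0}_{L^\infty}+CT$, and by Lemma \ref{lin} the operators $\mathcal L_{f^s}$ have uniformly bounded inverses. Since
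\[
\mathcal L_{f^s}\,\partial_sf^s=(V\partial_V\OT,\ f_0),
\]
the curve is uniformly Lipschitz in $\EE_1^\alpha$. It thus extends to the endpoint of any interval on which it is defined, and then beyond that endpoint. So it reaches $s=1$. The bounds \eqref{bound} follow from \eqref{boot} and \eqref{Econtrols}.

Suppose that another classical solution $f+h$ agrees with $f$ up to a time $t_0<T$. By Lemma \ref{smooth},
\[
\norm{h_t-\partial_f\OT(f,V)h}_{C^{\alpha/2}}\le C_*\norm h^2_{C^{1,\alpha/2}} .
\]
Lemma \ref{lin} on $[t_0,t_1]$ shows that $S=\sup_{[t_0,t_1]}\norm h_{C^{1,\alpha/2}}$ satisfies $S\le C_*S^2$. Since $S\to0$ as $t_1\downarrow t_0$, $h$ vanishes for a further time. This proves uniqueness. As $T$ was arbitrary, the solution is global.

The constant medium $\bK$ satisfies \eqref{H} trivially, so $\bar f$ exists and obeys \eqref{boot} as well. Lemma \ref{green} and \eqref{boot} give $|I_r^\pm|\lesssim\ell^{m+b}D\,r^{-b}$ for $r\le L$. After decreasing $\delta$, Proposition \ref{dist} with $\gamma=b$ yields \eqref{rate}.\qed

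\subsection{Proof of Theorem \ref{per}}
We rescale by $f(t,x)=f^\ep(\ep t,\ep x)/\ep$. The rescaled data have $D\lesssim D_0$. Constants may now depend on $K$ and $\gamma$.

Let $\chi_i$ and $S_i$ be the usual correctors and flux correctors. They are smooth and periodic, $S_i$ is skew-symmetric, and
\[
(K-\bK)e_i=\dv S_i-K\nabla\chi_i .
\]
Let $\dv(K\nabla w)=0$ in a cube $Q$ of side $r\ge4$. Let $\zeta\in C_c^\infty(Q)$ be a cutoff with $|\nabla\zeta|\lesssim1$, equal to $1$ at distance more than $1$ from $\partial Q$. Then
\[
\int_Q\nabla w\cdot\big(\dv(\zeta S_i)-K\nabla(\zeta\chi_i)\big)=0 .
\]
So $\int_Q(K-\bK)\nabla w$ is bounded by a constant times the integral of $|\nabla w|$ over the boundary layer of width $1$. This gives \eqref{H} with $\beta=1/2$ and $\ell=\ell(K)$, and Theorem \ref{main} applies.

To improve the rate, insert the corrector identity in \eqref{id} and integrate by parts. The equation for $q^\pm$ and the skew-symmetry of $S_i$ remove the second derivatives of $q^\pm$. By \eqref{ker} and \eqref{boot},
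\[
|I_r^\pm|\lesssim\int_\Gamma|\nabla q^\pm||\nabla\Phi|+\int_{\Omega^\pm}|\nabla q^\pm||\nabla^2\Phi|\lesssim\frac{E+\cN_r^*}r\lesssim\frac Dr .
\]
Directly from \eqref{id} we also have $|I_r^\pm|\lesssim\cN_r^*\lesssim D$. Hence $|I_r^\pm|\lesssim Dr^{-\gamma}$. Proposition \ref{dist} gives $|f-\bar f|\lesssim DL^{1-\gamma}$ in the rescaled variables, which is the assertion.\qed

\subsection{Proof of Theorem \ref{ran}}
The fields $K$ and $K_L$ satisfy \eqref{K} with a deterministic $\lambda$. The field $K$ is $\Z^n$-stationary, and its range of dependence is at most some integer $r_0>\operatorname{diam}\operatorname{supp}\phi$. For a cube $Q$ let
\[
\mathcal J(Q)=\sup_{|\mathbf a|\le1}\ \sup_w\fint_Q\Big(-\frac12\nabla w\cdot K\nabla w-\mathbf a\cdot(K-\bK)\nabla w\Big),
\]
where $w\in H^1(Q)$ ranges over the solutions of $\dv(K\nabla w)=0$. Let $Q_j$ be the centered cube of side $r_03^j$. We use the following consequence of the convergence theorem for subadditive quantities \cite[Theorem 2.4 and Proposition 2.8]{AKM}, which goes back to \cite{AS}. For a uniformly elliptic stationary field with finite range of dependence, there are $\beta\in(0,\frac14]$ and $C,c>0$ such that
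\begin{equation}\label{akm}
\mathbb P\big[\mathcal J(Q_j)>C3^{-2\beta j}\big]\le C\exp(-c\,3^{j/2}).
\end{equation}
Optimizing over multiples of $w$ gives
\[
\Big|\fint_Q(K-\bK)\nabla w\Big|^2\le2\lambda\,\mathcal J(Q)\fint_Q|\nabla w|^2 .
\]

Let $L$ be large and put $\ell=(\log L)^3$. For $r\in[\ell,L]$, tile $\R^n$ by integer translates of the largest $Q_j$ whose side is at most $r/2$. On each of these cubes $K_L$ has the same law as $K$. For each $j$ there are at most $L^n$ such translates modulo $L\Z^n$. By \eqref{akm} and a union bound, $K_L$ satisfies \eqref{H} except on an event of probability at most
\[
CL^n\sum_{3^j\ge\ell/(6r_0)}\exp(-c\,3^{j/2})\le L^{-2}.
\]
Outside this event, Theorem \ref{main} applies to all data with $D_0\le(\log L)^{-6m-1}$. The estimates \eqref{bound} and \eqref{rate} give the conclusion, with $b=\beta/2$.\qed

\end{document}
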